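\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Mbar}{\overline{M}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\PGL}{PGL}
\newcommand{\defn}{\textbf}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\title{Ample Line Bundles on $\Mbar_{0,n}$ and Base Points}
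\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The known projective embeddings of $\Mbar_{0,n}$ suggest that every ample line bundle on it might be very ample, as on a smooth toric variety or a flag variety. We show that this fails in a strong sense. In characteristic zero, for each fixed large $n$ and every $m$, there is an ample line bundle on $\Mbar_{0,n}$ none of whose first $m$ powers is base point free. The main step is to construct a rigid curve that meets the interior of the moduli space and spans an extremal ray of the cone of curves. We obtain it from Alexeev's disproof of the F-conjecture by gluing copies of an extremal class along cross-ratios.
\end{abstract}

\section{Introduction}

The moduli space $\Mbar_{0,n}$ of stable $n$-pointed rational curves has long been studied by analogy with toric varieties and flag varieties. Projective embeddings are where the analogy has worked best. Keel and Tevelev \cite{KT} proved that the log canonical bundle is very ample and has a Koszul coordinate ring. Their embedding factors through $\bP^1\times\cdots\times\bP^{n-3}$, where Cavalieri, Gillespie and Monin \cite{CGM} computed its multidegree in terms of parking functions, and Gillespie, Griffin and Levinson \cite{GGL} established its equations. The multidegrees of all the other embeddings built from Kapranov maps and forgetful maps were studied in \cite{BELL}.

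This paper asks which line bundles embed $\Mbar_{0,n}$ at all. On a smooth projective toric variety or a flag variety every ample line bundle is very ample, and on an abelian variety its third power is. The evidence for $\Mbar_{0,n}$ has pointed the same way. Moon and Swinarski \cite{MS} showed that every $S_n$-invariant ample line bundle is very ample for $n\le 11$, and that its square is very ample for $n\le16$; see also Fedorchuk \cite{Fed}. To our knowledge, no ample line bundle on any $\Mbar_{0,n}$ was known that is not very ample. We prove the following two results.

\begin{thm}\label{thm:main-1}
There is an integer $n_0$ such that the following holds over every field of characteristic zero. For every $n\ge n_0$ and every $m\ge1$, there is an ample line bundle $L$ on $\Mbar_{0,n}$ such that each of
\[
L,\ L^{\otimes 2},\ \ldots,\ L^{\otimes m}
\]
has a base point. In particular, none of them is very ample.
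\end{thm}

\begin{thm}\label{thm:main-2}
For some $n\ge5$ there is an irreducible curve in $\Mbar_{0,n}$ over $\Qbar$ that meets $M_{0,n}$ and spans an extremal ray of the closed cone of curves. The only irreducible curves on this ray are its finitely many Galois conjugates.
\end{thm}

Note that $n_0$ does not depend on $m$. Thus on one fixed $\Mbar_{0,n}$, no single power makes all ample line bundles base point free.

Both theorems rest on the failure of the \textit{F-conjecture}. This conjecture predicted that the one-dimensional boundary strata span the cone of curves \cite{GKM}. It holds for $n\le8$ \cite{KM,FM}, and Alexeev \cite{Ale} has recently disproved it for large $n$. We use only the statement of his theorem, recalled as Theorem \ref{thm:alexeev}. It implies that some unexpected extremal ray exists, but it does not describe that ray, which could contain no curve at all. Keel and McKernan \cite{KM} showed that an interior curve spanning an edge of the cone must be rigid. Castravet and Tevelev \cite{CT} constructed rigid curves by prescribing cross-ratios, and found that their examples are numerically sums of strata. Theorem \ref{thm:main-2} supplies a rigid curve that is extremal.

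Following \cite{CT,Ale}, we regard a curve in $\Mbar_{0,n}$ as a configuration of points on a line over a function field, and we record which cross-ratios are constant. If a class is extremal and is not the class of a stratum, then it forces at least five points to move together. By gluing copies of the class along four points at a time, we transmit motion from one cross-ratio to others. This prevents the classical ruler constructions of von Staudt from degenerating, and those constructions then impose arbitrary polynomial equations. Their use to encode equations is familiar from Mn\"ev's universality theorem; see \cite{Vak}.

For Theorem \ref{thm:main-1} we impose the equations of a surface that has infinitely many fibrations by double covers of an elliptic curve. This step adapts Koll\'ar's example of a surface on which no fixed power of every ample line bundle is very ample \cite[Example 1.5.7]{Laz}. The proof gives no useful value of $n_0$.

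Section \ref{sec:bg} collects the geometric and combinatorial background. In Section \ref{sec:copies} we glue copies of an extremal class and find one that fixes the cross-ratios of five points. Section \ref{sec:rigid} proves Theorem \ref{thm:main-2}, and Section \ref{sec:ample} proves Theorem \ref{thm:main-1}.

\section{Background}\label{sec:bg}

Every line bundle on $\Mbar_{0,n}$ is defined over $\bQ$, since the boundary divisors generate the Picard group. Ampleness and base point freeness are unchanged by field extension. We therefore work over $\Qbar$ throughout.

\subsection{Geometry}

\subsubsection{Cones of curves}

A reference for this material is \cite[Chapter 1]{Laz}. We write line bundles additively. For a projective variety $X$, let $\NE(X)\subset N_1(X)$ be the closed convex cone spanned by the classes of curves. The classes in it of degree $1$ against an ample divisor form a compact set. By Kleiman's criterion, a line bundle is ample if and only if it is positive on $\NE(X)\smallsetminus\{0\}$.

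A nonzero class is \defn{extremal} if it spans an extremal ray of $\NE(X)$. We use two standard consequences of compactness.
\begin{enumerate}
\item[(C1)] Every class in $\NE(X)$ is a finite sum of extremal classes. If an extremal class lies in the closed convex cone spanned by a set $\Sigma\subset\NE(X)$, then every open cone containing it meets $\Sigma$.
\item[(C2)] Let $\mathcal C\subset\NE(X)$ be a closed cone on which a divisor $\Psi$ is nonnegative. If $L$ is positive on the nonzero classes of $\mathcal C\cap\Psi^\perp$, then $L+a\Psi$ is positive on the nonzero classes of $\mathcal C$ for all large $a$.
\end{enumerate}

\begin{lemma}\label{lem:contracted}
Let $Y\subset X$ be closed, and let $\Phi$ be a line bundle on $X$ whose restriction to $Y$ is base point free. Suppose that $\gamma$ lies in the closed convex cone spanned by the curves in $Y$, and that $\Phi\cdot\gamma=0$. Then $\gamma$ lies in the closed convex cone spanned by the curves in $Y$ of $\Phi$-degree zero.
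\end{lemma}

\begin{proof}
Otherwise some divisor $D$ is negative on $\gamma$ and positive on the nonzero classes of the second cone. Then $D$ is ample on every fiber of the morphism defined by $\Phi|_Y$. So $D+a\Phi$ is ample on $Y$ for large $a$, which gives $D\cdot\gamma\ge0$, a contradiction.
\end{proof}

\subsubsection{The moduli space and its cross-ratio classes}

Write $\Mbar_A$ for the moduli space of stable rational curves marked by a finite set $A$, and $\pi_T:\Mbar_A\to\Mbar_T$ for the map that remembers the marks in $T$. For $|S|=4$, the map $\pi_S$ to $\Mbar_S\cong\bP^1$ is a cross-ratio, and we put $X_S=\pi_S^*\cO(1)$. The cross-ratios together embed $\Mbar_A$ \cite{GHP}, so
\begin{equation}
H=\sum_{|S|=4}X_S
\end{equation}
is ample.

Fix a mark $\infty\in A$. The classes $\pi_{T\cup\{\infty\}}^*\psi_\infty$, for $T\subset A\smallsetminus\{\infty\}$ with $|T|\ge3$, form a basis of the Picard group \cite{LLPP}. When that mark is placed at infinity, the map defined by such a class has as coordinates the differences of the points marked by $T$ \cite{Kap}.

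A surjection $A\to A'$ defines an \defn{attaching map} $\Mbar_{A'}\to\Mbar_A$, which replaces each mark by a fixed tail carrying its preimage. Its effect on numerical classes does not depend on the tails. The images of the attaching maps with $|A'|=4$ are the \defn{F-curves}.

\begin{thm}[{\cite[Theorem 1.1]{Ale}}]\label{thm:alexeev}
For some $n$, there is a curve in $\Mbar_{0,n}$ over $\Qbar$ whose class is not a nonnegative combination of classes of F-curves.
\end{thm}

\subsection{Combinatorics}

\subsubsection{Configurations and free sets}

Let $\Omega$ be an algebraic closure of $\Qbar(t)$, and call the elements of $\Qbar$ \defn{constants}. If $z\in\Omega$ lies in a finite extension $\Qbar(\Gamma)$ of $\Qbar(t)$, where $\Gamma$ is a smooth projective curve, its \defn{height} is
\[
h(z)=\deg(z:\Gamma\to\bP^1)\big/[\Qbar(\Gamma):\Qbar(t)].
\]
The height vanishes exactly on constants. The sum, difference, product and quotient of $z$ and $w$ have height at most $h(z)+h(w)$.

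\begin{defi}
A \defn{configuration} on $A$ is a map $x:A\to\bP^1(\Omega)$, not necessarily injective. A four-element set $S\subset A$ is \defn{free} for $x$, or \defn{$x$-free}, if $x(S)$ consists of four distinct points with nonconstant cross-ratio. We regard a finite subset of $\bP^1(\Omega)$ as a configuration on itself.
\end{defi}

The \defn{chain} through three distinct points is the set that becomes $\bP^1(\Qbar)$ when they are moved to $\infty,0,1$. A fourth point forms a free set with them exactly when it is off their chain. Hence, if an injective configuration has a free set, then any three of its points lie in one. The chains through $\infty$ are the affine lines of the $\Qbar$-vector space $\Omega$, completed by $\infty$.

An injective configuration $x$ defined over $\Qbar(\Gamma)$ gives a morphism $f:\Gamma\to\Mbar_A$. For an arbitrary $x$, we apply this to the set $x(A)$ and compose with an attaching map, taking $f$ constant if $|x(A)|\le3$. The \defn{class} of $x$ is
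\[
[x]=f_*[\Gamma]\big/[\Qbar(\Gamma):\Qbar(t)].
\]
It is invariant under $\PGL_2(\Omega)$, and $\pi_{T*}[x]=[x|_T]$. The number $X_S\cdot[x]$ is the height of the cross-ratio if $S$ is free, and is zero otherwise.

\begin{example}
On five marks, the configuration $(\infty,0,1,2,t)$ gives a fiber of the map forgetting the last mark. Its free sets are those containing that mark. The configuration $(\infty,0,1,t,t)$ gives an F-curve.
\end{example}

The generic point of an irreducible curve in $\Mbar_A$ is a stable curve over a function field. Contracting it onto one of its components gives a configuration on $A$. We call these configurations the \defn{pieces} of the curve. Any three marks have distinct values in exactly one piece. Since boundary strata are products, the class of the curve is a sum of positive multiples of the classes of its pieces.

\subsubsection{Realizations of extremal classes}

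\begin{defi}
For $r\in\NE(\Mbar_A)$, a set $S$ is \defn{$r$-free} if $X_S\cdot r>0$. A \defn{realization} of $r$ is a configuration with the same free sets as $r$. A statement about realizations holds \defn{near $r$} if it holds for all those whose class lies in some open cone containing $r$.
\end{defi}

\begin{lemma}\label{lem:approx}
Every open cone containing an extremal class $r$ contains the class of a realization of $r$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:contracted} with $Y=\Mbar_A$ and with $\Phi$ the sum of the $X_S$ that vanish on $r$. Passing to pieces, we see that $r$ lies in the closed convex cone spanned by the configurations whose free sets are all $r$-free. By (C1), these have classes arbitrarily close to the ray of $r$. For those close enough, every $r$-free set is free.
\end{proof}

\begin{defi}
An extremal class $r$ on $\Mbar_A$ is \defn{interior} if $|A|\ge5$ and any two elements of $A$ lie in an $r$-free set. All realizations of an interior class are injective.
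\end{defi}

Let $r$ be any extremal class on $\Mbar_B$. Choose realizations whose rays converge to that of $r$. After passing to a subsequence, they all have the same fibers. Let $p:B\to A'$ be the quotient by these fibers. Then $r$ is the image of a class $r'\in\NE(\Mbar_{A'})$ under the attaching map. That map is injective on classes, since a forgetful map is a left inverse, so $r'$ is extremal. If $|A'|=4$, then $r$ is a multiple of an F-curve, and otherwise $r'$ is interior. We call $(r',p)$ the \defn{reduction} of $r$. For every realization $x'$ of $r'$, the configuration $x'\circ p$ is a realization of $r$.

Theorem \ref{thm:alexeev} and (C1) now give the only consequence of Alexeev's theorem that we need.

\begin{corollary}\label{cor:interior}
There exists an interior class.
\end{corollary}

\section{Interior classes and their copies}\label{sec:copies}

In this section we turn an arbitrary interior class into one that fixes the cross-ratios of five of its points. Call an injective configuration \defn{planar} if, in some coordinate, one of its points is $\infty$ and the others lie in $\Qbar+\Qbar v$ for some $v\in\Omega$.

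\begin{lemma}\label{lem:planar}
Near an interior class $r$, no realization is planar.
\end{lemma}

\begin{proof}
Let $x$ be a planar realization. The degree of $\pi_{T\cup\{\infty\}}^*\psi_\infty$ on $[x]$ is $0$ if $x(T)$ lies on a line of the plane $\Qbar+\Qbar v$, and is $h(v)$ otherwise. So planar configurations span only finitely many rays, and it suffices to show that $[x]$ is not a multiple of $r$.

There are at least four finite points, and they are not collinear. Choose one, $x(a)$, such that the others are still not collinear. Choose an affine function $\ell$ on the plane that vanishes at $x(a)$ and at none of the others, and translate so that $\ell(0)\ne0$. For $s\in\Qbar$, put
\[
x^s(b)=\frac{x(b)}{\ell(x(b))+s},\qquad x^s(\infty)=\infty .
\]
For general $s$, and for $s=0$, this formula is a projective transformation of the plane. Hence $[x^s]=[x]$ for general $s$. The limit of these curves at $s=0$ contains the curve of $x^0$, which is nonconstant and has $x^0(a)=\infty$. If $[x]$ were a multiple of the extremal class $r$, then so would $[x^0]$ be. But no $x^0$-free set contains both $a$ and $\infty$.
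\end{proof}

\begin{defi}
A \defn{copy} of an injective configuration $x$ is a configuration $g\circ\tau\circ x$, where $g\in\PGL_2(\Omega)$ and $\tau$ is an automorphism of $\Omega$ fixing the constants. Two copies are \defn{adjacent} if their images have a free set in common.
\end{defi}

A copy defines the same irreducible curve as $x$, so its class is a positive multiple of $[x]$. The automorphisms $\tau$ act transitively on nonconstants. So any ordered free set of $x$ can be sent to any ordered free set in $\bP^1(\Omega)$ by a copy. We often identify a copy with its image.

\begin{lemma}\label{lem:link}
Let $Q$ be a nonplanar configuration containing $0$ and $\infty$, and let $a,b\in Q$ be finite and nonzero. Then for some $f\in Q$, the copy $bf/Q$ is adjacent to both $Q$ and $(b/a)Q$.
\end{lemma}

\begin{proof}
Choose a finite $f\in Q$ outside $\Qbar a+\Qbar b$. The common free sets are $\{\infty,0,b,f\}$ and $\{\infty,0,b,bf/a\}$.
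\end{proof}

Fix an interior class $r$ on $\Mbar_A$ and an ordered $r$-free set $S_0$. By Lemmas \ref{lem:approx} and \ref{lem:planar}, there are nonplanar realizations $x_1,x_2,\ldots$ whose rays converge to that of $r$. Normalize them so that $x_i(S_0)=(\infty,0,1,u)$. Here $u$ depends on $i$, as do similar symbols below. All finite points of $x_i$ then have height at most $H\cdot[x_i]$.

\begin{defi}
A \defn{bounded extension} is a sequence of sets $B_i\subset\bP^1(\Omega)$ of bounded size, with $x_i(A)\subset B_i$, whose finite points have height $O(H\cdot[x_i])$.
\end{defi}

Given a bounded extension, pass to a subsequence and label all the $B_i$ by one set $B$, so that the following data do not depend on $i$: the free sets of $B_i$, the map $x_i:A\to B$, and the set of maps $A\to B$ that are copies of $x_i$. We call these maps the \defn{copies in $B$}. Each gives a projection $\Mbar_B\to\Mbar_A$. The classes $[B_i]/(H\cdot[x_i])$ are bounded, so we may also assume that they converge to a class $\beta$.

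\begin{lemma}\label{lem:limit}
Whenever $\beta$ is written as a finite sum of classes in $\NE(\Mbar_B)$, some summand $\gamma$ has the following properties.
\begin{enumerate}
\item[\textup{(P1)}] Every $\gamma$-free set is free in $B_i$.
\item[\textup{(P2)}] If a copy in $B$ contains a $\gamma$-free set, then the projection of $\gamma$ to that copy is a positive multiple of $r$.
\item[\textup{(P3)}] The set $x_i(S_0)$ is $\gamma$-free.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $X_S\cdot\beta=0$ if $S$ is not free in $B_i$, and $\beta$ projects into $\bR_{\ge0}r$ on each copy. Since the $X_S$ are nef and $r$ is extremal, the same holds for every summand. This gives (P1) and (P2). The set $x_i(S_0)$ is $\beta$-free, so it is free for some summand.
\end{proof}

\subsection{Triangles and parallelograms}\label{sec:triangles}

Let $\zeta$ be a root of $\zeta^2-\zeta+1$. Starting from $x_i(A)\cup\{\zeta\}$, repeat the following operation a fixed number of times. Adjoin all sums, differences, products and quotients of the finite points present. Then, for each ordered free set present, adjoin one copy of $x_i$ sending $S_0$ to it. The result is a bounded extension, because the heights of the cross-ratios in a copy are at most a constant times the height of the one indexed by $S_0$.

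Every point and copy used in the rest of this section is produced within a number of rounds bounded by an absolute constant. We take more rounds than this, and the rules below are asserted only for the points to which we apply them.

By (C1) and Lemma \ref{lem:limit}, there is an extremal class $\gamma$ satisfying (P1)--(P3). Let $(r',p)$ be its reduction. Fix one $i$, let $x'$ be any realization of $r'$, and put
\[
\rho=x'\circ p:B_i\to\bP^1(\Omega).
\]
By (P2), on each copy containing a $\rho$-free set, $\rho$ is a realization of $r$. By (P3) this applies to $x_i(A)$. So $\rho$ takes at least five values, and $r'$ is interior.

Choose any point of $B_i$, and take coordinates on the source and the target in which it and its image are $\infty$. Call $a,b,c\in B_i$ a \defn{triangle} if $\{\infty,a,b,c\}$ is $\rho$-free. This means that $\rho(a),\rho(b),\rho(c)$ are finite and not on an affine line over $\Qbar$. By (P1), if collinear points have finite images, then the images are collinear.

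\begin{lemma}\label{lem:parallelogram}
If $a,b,c$ is a triangle, then any three of the points $a,\,b,\,c,\,a+b-c$ form a triangle.
\end{lemma}

\begin{proof}
Let $S$ be $\rho$-free, and let $g\in\PGL_2(\Omega)$ fix two points of $S$ and send the third to the fourth. We claim that $gS$ is $\rho$-free. By (P1), $S$ lies in a copy $Q$. Put the two fixed points at $0$ and $\infty$. By Lemma \ref{lem:link}, some copy is adjacent to both $Q$ and $gQ$. Applying (P2) to the three copies in turn proves the claim.

If $g_1,g_2$ are two such transformations for $S$, then $g_1g_2g_1^{-1}$ is one for $g_1S$. So $g_1g_2S$ is $\rho$-free, and likewise for products of three. In a coordinate with $(a,b,c)=(0,1,v)$, take
\[
g_1(z)=1+\frac{z-1}{1-v},\qquad g_2(z)=v+\frac{v-1}{v}(z-v),\qquad g_3(z)=vz .
\]
Then $g_1g_2g_3(z)=1-z$. Hence $a,b,d$ is a triangle, where $d=a+b-c$.

Applying this to $a,d,b$ shows that $a,d,e$ is a triangle, where $e=2a-c$. The points $a,c,e$ are collinear, so the line through $\rho(a)$ and $\rho(c)$ is the line through $\rho(a)$ and $\rho(e)$. It does not contain $\rho(d)$. Thus $a,c,d$ is a triangle, and so is $b,c,d$ by symmetry.
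\end{proof}

\begin{prop}\label{prop:nonfree}
Some interior class has a four-element set that is not free.
\end{prop}

\begin{proof}
Suppose not, and apply the construction above to the class from Corollary \ref{cor:interior}. Since $r'$ is interior, any four points with distinct images under $\rho$ form a $\rho$-free set. Write $a\sim b$ if $\rho(a)=\rho(b)$.

The points $\infty,0,1,u$ are pairwise inequivalent. By (P1), $\zeta$ is equivalent to one of $\infty,0,1$. The transformation $z\mapsto1/(1-z)$ permutes these three cyclically and fixes $\zeta$. After changing the coordinate and renaming $u$, we may assume that $\zeta\sim1$.

\textbf{Claim.} If $\lambda\in\{\zeta,\zeta^{-1}\}$ and $\lambda\sim1$, then $\lambda-1\sim0$.

We use Lemma \ref{lem:parallelogram} repeatedly. The triangle $0,\lambda,u$ shows that $w=u+\lambda$ is inequivalent to $\infty,0,1,u$. The triangle $0,w,1$ shows that $v=w-1$ is inequivalent to $\infty$ and $w$. Since $\{\infty,u,w,v\}$ is not free, $v\sim u$. Now $1,u,1+u$ is a triangle, and hence so is $1,v,1+u$. It follows that $1+v-(1+u)=\lambda-1$ is inequivalent to $\infty$ and $1$. Since $\{\infty,0,1,\lambda-1\}$ is not free, the claim follows.

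Taking $\lambda=\zeta$ gives $\zeta-1\sim0$. The claim also holds in the coordinate $1/z$, where we take $\lambda=\zeta^{-1}$. It then says that the point $z=1/(\zeta^{-1}-1)=\zeta-1$ is equivalent to $z=\infty$. This is a contradiction.
\end{proof}

\subsection{Framed classes}

\begin{defi}
An interior class is \defn{framed} if there are five marks such that, near the class, every realization sends them to a tuple projectively equivalent to $(\infty,0,1,-1,2)$.
\end{defi}

\begin{prop}\label{prop:framed}
There exists a framed class.
\end{prop}

\begin{proof}
Take $r$ as in Proposition \ref{prop:nonfree}, and choose $S_0$ so that its first three elements lie in a set that is not free. Then $x_i(A)$ contains $\infty,0,1,u$ and a constant $\lambda\ne0,1$. We show that the class $r'$ of Section \ref{sec:triangles} is framed.

Let $x'$ be a realization near $r'$. Normalize $\rho$ to fix $\infty,0,1$, and write $a'=\rho(a)$. The restriction of $\rho$ to $x_i(A)$ is a realization near $r$. So by Lemma \ref{lem:planar}, some finite $z\in x_i(A)$ has $z'\notin\Qbar+\Qbar u'$. Call $a,b$ \defn{independent} if $0,a,b$ is a triangle, and write $\propto$ for proportionality by a nonzero constant.

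\textbf{Step 1.} If $a,b$ are independent, then $(-a)'\propto a'$, and $(a+b)'$ is a combination of $a'$ and $b'$ with nonzero constant coefficients.

By Lemma \ref{lem:parallelogram}, $b$ is independent of $b-a$ and then of $-a$. So $(-a)'$ is finite and nonzero, and the first assertion follows from (P1).

For the second, consider any triangle $c_1,c_2,c_3$. The copy sending $S_0$ to $(\infty,c_1,c_2,c_3)$ contains $c_1+\lambda(c_2-c_1)$. So the image of this point is finite, lies on the line through $c_1'$ and $c_2'$, and differs from both. It follows that $((1-\lambda)a)'\propto a'$ and $(\lambda b)'\propto b'$. Hence the image of
\[
w=\lambda b+\lambda\big((1-\lambda)a-\lambda b\big)=\lambda(1-\lambda)(a+b)
\]
lies in the span of $a'$ and $b'$. By Lemma \ref{lem:parallelogram}, $a+b$ is independent of each of $a$ and $b$. Two more applications of the same rule give $w'\propto(a+b)'$, which finishes Step 1.

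\textbf{Step 2.} If $a',b'$ is a basis of $\Qbar+\Qbar u'$, then there are $a_0\propto a'$ and $b_0\propto b'$ with $(a\pm b)'\propto a_0\pm b_0$.

By Step 1, $(a+b+z)'=a_0+b_0+z_0$ with $a_0\propto a'$, $b_0\propto b'$ and $z_0\propto z'$. The three ways of grouping the sum give
\[
(a+b)'\propto a_0+b_0,\qquad (a+z)'\propto a_0+z_0,\qquad (b+z)'\propto b_0+z_0 .
\]
Since $a-b=(a+z)-(b+z)$, the nonzero vector $(a-b)'$ lies both in the span of $a_0,b_0$ and in the span of $a_0+z_0,\,b_0+z_0$. Hence $(a-b)'\propto a_0-b_0$.

\textbf{Step 3.} By Step 1 and induction, $(u+j)'\propto u'+s_j$ for constants $s_j$, where $0\le j\le12$. Here $s_0=0$ and $s_1\ne0$. Step 2 with $a=u+j$ and $b=1$ gives $s_{j+1}-s_j=s_j-s_{j-1}$, so $s_j=js_1$. By (P1), the points $(u+j)'$ lie on one affine line, and this line misses the origin. Projecting from the origin shows that they have the same cross-ratios as the integers $j$.

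Finally, $z\mapsto12/(z+2)$ sends $(\infty,0,1,-1,2)$ to $(0,6,4,12,3)$. So the five marks $p(u+j)$, for $j=0,6,4,12,3$, frame $r'$.
\end{proof}

\section{Collineations and rigid extremal curves}\label{sec:rigid}

Section \ref{sec:copies} used only boundedly many copies, while the equations of the curves $x_i$ may become arbitrarily complicated. We now fix one $x_i$ and impose its equations using constant cross-ratios alone.

\begin{defi}
Let $W\subset\bP^1(\Omega)$ be finite. A \defn{collineation} of $W$ is a configuration $\rho:W\to\bP^1(\Omega)$ whose free sets are all free in $W$. A \defn{conjugate} of $W$ is the restriction to $W$ of $g\circ\tau$, where $g\in\PGL_2(\Omega)$ and $\tau$ is any field automorphism of $\Omega$.
\end{defi}

A conjugate is a collineation. It defines a Galois conjugate of the curve of $W$, so its class is a positive multiple of $[W]$.

\begin{lemma}\label{lem:forcing}
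Let $\rho$ be a collineation of a set containing all the points at which it is evaluated below.
\begin{enumerate}
\item[\textup{(a)}] Let $v,w,v',w'\in\Omega^\times$ with $v'/w'$ nonconstant. If $\rho(\pm\epsilon v)=\pm\epsilon v'$ and $\rho(\epsilon^2w)=\epsilon^2w'$ for $\epsilon=1,2$, then $\rho(v^2/w)=v'^2/w'$.
\item[\textup{(b)}] Let $z,z'$ be nonconstant. If $\rho$ fixes $\infty,\frac12,2,-1$, and $\rho(-z)=-z'$ and $\rho(2/z)=2/z'$, then $\rho(z+1)=z'+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\rho$ fixes four distinct points $a_1,b_1,a_2,b_2$ of $\bP^1(\Qbar)$. Let $T_l\subset\PGL_2(\Qbar)$ be the group fixing $a_l$ and $b_l$. Suppose that $y'$ is nonconstant and that $\rho(g_ly)=g_ly'$ for some $g_l\in T_l$, for $l=1,2$. The point $y$ lies on the chain through $a_l,b_l,g_ly$. So $\rho(y)$ lies on the chain through $a_l,b_l,g_ly'$, which is $\{a_l,b_l\}\cup T_ly'$. Now $T_1\cap T_2$ is trivial, and $\PGL_2(\Qbar)$ acts freely on nonconstants. Hence the two chains meet only in $y'$, and $\rho(y)=y'$.

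For (a), divide the source by $v$ and the target by $v'$, and take $y=v/w$, $g_1(y)=1/y$ and $g_2(y)=4/y$. For (b), take $y=z+1$, $g_1(y)=1-y$ and $g_2(y)=2/(y-1)$.
\end{proof}

\begin{prop}\label{prop:rigid}
There are a finite set $A^*\subset\bP^1(\Omega)$, containing $\infty,0,1,-1$ and a nonconstant $u$, and a divisor $D$ on $\Mbar_{A^*}$ with the following properties. We have $D\cdot[A^*]<0$, and every collineation $\rho$ of $A^*$ with $D\cdot[\rho]<0$ is a conjugate of $A^*$.
\end{prop}

\begin{proof}
\textbf{Step 1. The divisor.} Let $r$ be framed. Choose realizations $x_i$ as in Section \ref{sec:copies}, with the frame at $\infty,0,1,-1,2$ and with $x_i(S_0)=(\infty,0,1,u)$. List as $y_1,\ldots,y_s$ the nonconstant points of $x_i(A)$, together with the products $cu$ for the nonzero constants $c\in x_i(A)$. Put $K=\bQ(y_1,\ldots,y_s)$.

Call a copy \defn{linked} if a sequence of adjacent copies in $B_i$ joins it to $x_i$. By Lemma \ref{lem:link}, there is a bounded extension $B_i\subset\bP^1(K)$ in which the copies
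\begin{equation}\label{eq:scaled}
2^ly\cdot x_i\qquad\big(|l|\le4,\ \ y\in\{1,y_1,\ldots,y_s\}\big)
\end{equation}
are all linked.

Let $\cU_0$ be an open cone containing $r$ that witnesses the frame, small enough that $X_S>0$ on $\cU_0$ for each $r$-free $S$. Let $\cU\subset N_1(\Mbar_B)$ be the open cone of classes that project into $\cU_0$ on every linked copy. A class satisfying (P2) and (P3) lies in $\cU$. So by Lemma \ref{lem:limit}, $\beta$ is not in the convex cone spanned by $\NE(\Mbar_B)\smallsetminus\cU$. That cone is closed, since the convex hull of a compact set is compact. Hence some divisor $D$ is positive on its nonzero classes and negative on $\beta$. Fix $i$ with $D\cdot[B_i]<0$, and identify $B$ with $B_i$.

Let $\rho_0$ be a collineation of $B$ with $D\cdot[\rho_0]<0$. Then $[\rho_0]\in\cU$, so on each linked copy $\rho_0$ is a realization of $r$ with class in $\cU_0$. We may normalize $\rho_0$ to fix $\infty,0,1$. Let $\cR$ be the set of all such normalized $\rho_0$, and write $y_j'=\rho_0(y_j)$ and $u'=\rho_0(u)$. The frames of the copies \eqref{eq:scaled} give
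\begin{equation}\label{eq:start}
\rho_0(\pm2^l)=\pm2^l,\qquad \rho_0(\pm2^ly_j)=\pm2^ly_j'\qquad(|l|\le4).
\end{equation}
The copies $x_i$ and $u\cdot x_i$ show that each $y_j'$ is nonconstant. Moreover, $X_{\{\infty,0,1,u\}}$ is positive on the compact set of classes in $\NE(\Mbar_B)$ with $H=1$ and $D\le0$. So there is a number $M$, independent of $\rho_0$, such that
\begin{equation}\label{eq:height}
h(y_j')\le M\,h(u').
\end{equation}

\textbf{Step 2. Forced values.} Call a finite set $W$ with $B\subset W\subset\bP^1(K)$ \defn{determined} if each $\rho_0\in\cR$ has at most one extension to a collineation of $W$. A finite union of determined sets is determined. Let $z\in K$, and let $z'\in\Omega$ depend on $\rho_0$. Write $z\leadsto z'$ if $z$ lies in a determined set on which every such extension sends $z$ to $z'$. Lemma \ref{lem:forcing} remains true with $\leadsto$ in place of $\rho$, provided its nonconstancy hypotheses hold for all $\rho_0\in\cR$: we adjoin the new point to the union of the sets already used.

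For nonzero $z$ and $z'$, say that $z$ has \defn{level $k$}, with value $z'$, if $\pm2^lz\leadsto\pm2^lz'$ for all $|l|\le k$. Suppose that $v$ and $w$ have level $k\ge4$ and that $v'/w'$ is always nonconstant. Then $v^2/w$ has level $k+1$, with value $v'^2/w'$. Indeed, for $|l|\le k+1$ write $l=2l_1-l_2$ with $l_2\in\{0,1\}$. Then $|l_1|\le k-1$, and Lemma \ref{lem:forcing}(a) applies to $2^{l_1}v$ and $\pm2^{l_2}w$.

Call $z$ \defn{good} if it has every level. By \eqref{eq:start}, the points $1$ and $y=y_j$ have level $4$. Applying the last paragraph to the pairs $(v,w)=(1,y)$, $(1,1/y)$, $(y,1)$ and $(y,y^2)$ raises both levels by one. So $1$ and all the $y_j$ are good. The good points are closed under the following operations, each of which acts on values by the same formula:
\begin{enumerate}
\item[(i)] $z\mapsto\pm2^lz$;
\item[(ii)] $z\mapsto v^2/z$, when $v$ is good and $v'/z'$ is always nonconstant;
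\item[(iii)] $z\mapsto z+1$, when $z$ is nonconstant and $z'$ is always nonconstant.
\end{enumerate}
For (iii), note that $1/z$ is good, and apply Lemma \ref{lem:forcing}(b) after scaling both sides by $\pm2^l$. In particular, the points $y_j+1$ and $u^{2^N}$ are good.

\textbf{Step 3. Imposing the equations.} Let $Y_1,\ldots,Y_s$ be indeterminates. The composites of the transformations (i)--(iii), with $v\in\{1,Y_j,Y_j+1\}$, form a group. It contains the scalings $z\mapsto v^2z$. So the elements $R\in\bQ(Y_1,\ldots,Y_s)$ for which it contains $z\mapsto z+R$ form an additive group that contains $1$ and is stable under multiplication by $\frac12$, $Y_j^2$ and $(Y_j+1)^2$. This additive group is then stable under multiplication by $Y_j$, so it contains $\bZ[Y_1,\ldots,Y_s]$.

Fix an integer polynomial $R$ and a composite equal to $z\mapsto z+R$. Substitute $y_j$ for $Y_j$, and apply the composite to $w=u^{2^N}$. The value $w'$ has height $2^Nh(u')$. By \eqref{eq:height}, each operation changes the height of the value by at most $2Mh(u')$. The heights in the source also change by bounded amounts. So for all large $N$, independently of $\rho_0$, the conditions in (ii) and (iii) hold at every step. We conclude that
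\begin{equation}\label{eq:translate}
w+R(y)\ \text{ is good, with value }\ w'+R(y').
\end{equation}

If $R(y)=0$, this says that both $w\leadsto w'$ and $w\leadsto w'+R(y')$. Apply it to finitely many generators of the ideal of relations among the $y_j$ over $\bQ$. We obtain a determined set $W_0$ such that, whenever $\rho_0$ extends to a collineation of $W_0$, the rule $y_j\mapsto y_j'$ defines a homomorphism $\bQ[y_1,\ldots,y_s]\to\Omega$. The source is a domain of dimension one and $u'$ is transcendental, so the homomorphism is injective. It therefore extends to an automorphism $\tau$ of $\Omega$.

\textbf{Step 4. The set $A^*$.} Replace $\cR$ by the subset of those $\rho_0$ for which such a $\tau$ exists. All relations $\leadsto$ remain valid. We claim that every $z\in K^\times$ is now good, with value $\tau(z)$. Since $\tau$ preserves nonconstancy, the conditions in (ii) and (iii) can be checked in $K$.

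Let $a\ne0$ lie in $\bZ[y_1,\ldots,y_s]$, and let $w=u^{2^N}$ with $N$ large. By \eqref{eq:translate}, $w^2+a$ is good. Hence so are, in turn,
\[
\frac{w^2}{w^2+a},\qquad 1+\frac{a}{w^2},\qquad \frac{a}{w^2},\qquad \frac{w^2}{a},\qquad a .
\]
For a quotient of two such elements, use $a/b=(aw)^2/(abw^2)$. This proves the claim.

Let $A^*$ be the union of $W_0$ and of determined sets witnessing $z\leadsto\tau(z)$ for all finite nonzero $z\in B$. Pull $D$ back to $\Mbar_{A^*}$, so that $D\cdot[A^*]<0$. Let $\rho$ be a collineation of $A^*$ with $D\cdot[\rho]<0$, normalized to fix $\infty,0,1$. By Step 3 it has an associated $\tau$, and by the claim $\rho$ agrees with $\tau$ on $B$. Both $\rho$ and $\tau|_{A^*}$ are collineations, and $A^*$ is determined. Hence they are equal.
\end{proof}

\begin{corollary}\label{cor:ray}
There are divisors $\Psi_1,\Psi_2$ on $\Mbar_{A^*}$ such that $\Psi_1$ is nef, $\Psi_2$ is nonnegative on $\NE(\Mbar_{A^*})\cap\Psi_1^\perp$, and
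\[
\NE(\Mbar_{A^*})\cap\Psi_1^\perp\cap\Psi_2^\perp=\bR_{\ge0}[A^*].
\]
\end{corollary}

\begin{proof}
Let $\Psi_1$ be the sum of the $X_S$ over the sets that are not free in $A^*$. By Lemma \ref{lem:contracted}, the face cut out by $\Psi_1$ is the closed convex cone spanned by the collineations of $A^*$. By Proposition \ref{prop:rigid}, each class in this face is a nonnegative multiple of $[A^*]$ plus a class of the face on which $D\ge0$. Take for $\Psi_2$ a positive integral multiple of $(H\cdot[A^*])D-(D\cdot[A^*])H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main-2}]
By Corollary \ref{cor:ray}, the curve of $A^*$ spans an extremal ray. Any irreducible curve on this ray has a piece whose class is a positive multiple of $[A^*]$. That piece is a collineation on which $D$ is negative, so it is a conjugate of $A^*$. Being injective, it is the only piece.
\end{proof}

\section{Ample line bundles and base points}\label{sec:ample}

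We now use copies of $A^*$ to build a face of a cone of curves that lies over a prescribed surface. Since $A^*$ is rigid, the number of copies no longer has to be bounded in advance.

\subsection{Harmonic maps}

Call an ordered quadruple \defn{harmonic} if it is projectively equivalent to $(\infty,0,1,-1)$. Its last point is the \defn{harmonic conjugate} determined by the first three. A map $\rho$ from a subset of a projective line to another projective line is \defn{harmonic} if it sends a harmonic quadruple $(a,b,c,d)$ to a harmonic quadruple whenever $\rho(a),\rho(b),\rho(c)$ are distinct. The quadruples
\begin{equation}\label{eq:harmonic}
(\infty,z,w,2z-w),\qquad \Big(z,w,\infty,\frac{z+w}2\Big),\qquad (z,-z,1,z^2),\qquad (1,-1,z,1/z)
\end{equation}
are harmonic whenever their first three points are distinct.

Let $V\subset(\bP^1)^s$ be a closed, geometrically integral surface defined over $\bQ$. Suppose that its coordinates $u_1,\ldots,u_s\in\bQ(V)$ are distinct and nonconstant. The next lemma is a version of von Staudt's theorem that allows points to collide.

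\begin{lemma}\label{lem:staudt}
There is a finite set $P\subset\bP^1(\bQ(V))$, obtained from $\{\infty,0,1,u_1,\ldots,u_s\}$ by successively adjoining harmonic conjugates, with the following property. Every harmonic map $\rho:P\to\bP^1(\bC)$ fixing $\infty,0,1$ satisfies $(\rho(u_1),\ldots,\rho(u_s))\in V(\bC)$.
\end{lemma}

\begin{proof}
By \eqref{eq:harmonic}, the finite points of a set that contains $\infty,0,1$ and is closed under harmonic conjugation form a field. So there is an increasing sequence of sets $P$ of the stated kind with union $\bP^1(\bQ(V))$.

For each $P$, the harmonic maps fixing $\infty,0,1$ form a Zariski closed subset of $\bP^1(\bC)^P$. The images of these subsets in $\bP^1(\bC)^s$ are closed and decreasing, so they stabilize. By compactness in the Euclidean topology, each point of the stable image comes from a harmonic map $\rho$ defined on all of $\bP^1(\bQ(V))$. It suffices to treat such a $\rho$.

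The map $\rho$ fixes $\bP^1(\bQ)$ pointwise. Let $\cO$ be the set of points with finite image. For $z\in\cO$ and $q\in\bQ$, write translation by $q$ as a product of two reflections with general rational centers. This gives $\rho(z+q)=\rho(z)+q$. For $z,w\in\cO$, the quadruples \eqref{eq:harmonic} give
\[
\rho(2z-w)=2\rho(z)-\rho(w),\qquad \rho\Big(\frac{z+w}2\Big)=\frac{\rho(z)+\rho(w)}2
\]
when $\rho(z)\neq\rho(w)$. Shifting $w$ by a rational number removes this restriction. So $\cO$ is an additive group, stable under halving, on which $\rho$ is additive. In the same way $\rho(z^2)=\rho(z)^2$, first when $\rho(z)\ne0,\pm1$ and then always. Hence $\cO$ is a ring and $\rho:\cO\to\bC$ is a homomorphism.

Finally, if $\rho(z)=\infty$, then $\rho(1/z)=0$. So for each $l$, one of $u_l$ and $1/u_l$ lies in $\cO$. Applying $\rho$ to the equations of $V$ in the corresponding affine chart finishes the proof.
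\end{proof}

\subsection{A face lying over a surface}

Fix $P$ as in Lemma \ref{lem:staudt}. Consider all tuples $(a,b,c,d,w)$ in $P$ such that $(a,b,c,d)$ is harmonic and $a,b,c,w$ are distinct with nonconstant cross-ratio on $V$. For each one, glue to $P$ a new set of labels in bijection with $A^*$, identifying $(\infty,0,1,-1,u)$ with $(a,b,c,d,w)$. Call these sets the \defn{blocks}, and let $I$ be the resulting set of labels. The cross-ratios of $\{\infty,0,1,u_l\}$ define a morphism
\[
U:\Mbar_I\to(\bP^1)^s .
\]

Let $\Xi_1$ be the sum of the pullbacks of $\Psi_1$ from all blocks, plus the $X_S$ for all $S\subset P$ with constant cross-ratio on $V$. Let $\Xi_2$ be the sum of the pullbacks of $\Psi_2$. Then $\Xi_1$ is nef and $\Xi_2$ is nonnegative on $\NE(\Mbar_I)\cap\Xi_1^\perp$. So
\[
\cF=\NE(\Mbar_I)\cap\Xi_1^\perp\cap\Xi_2^\perp
\]
is a face. Its classes project into $\bR_{\geq0}[A^*]$ on every block.

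\begin{defi}
A configuration $\rho$ on $I$ is \defn{admissible} if:
\begin{enumerate}
\item some $\{\infty,0,1,u_l\}$ is $\rho$-free;
\item no $S\subset P$ with constant cross-ratio on $V$ is $\rho$-free;
\item on each block, $\rho$ either has no free set or is a conjugate of $A^*$.
\end{enumerate}
We normalize it to fix $\infty,0,1$. Let $\Gamma_\rho$ be the smooth projective curve whose function field is generated over $\Qbar$ by the finite values of $\rho$. It comes with a map $f_\rho:\Gamma_\rho\to\Mbar_I$, and we put $G_\rho=U(f_\rho(\Gamma_\rho))$.
\end{defi}

\begin{prop}\label{prop:face}
\begin{enumerate}
\item[\textup{(a)}] If $\rho$ is admissible, then $[\rho]\in\cF$ and $G_\rho\subset V$.
\item[\textup{(b)}] If $r\in\cF$ is extremal and $U_*r\ne0$, then near $r$ every realization is admissible.
\item[\textup{(c)}] There is an integer $e$ such that the following holds for every irreducible curve $G\subset V$ of sufficiently large degree. Some admissible $\rho$ has $G_\rho=G$, and for every such $\rho$ the map $\Gamma_\rho\to G$ has degree at most $e$.
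\end{enumerate}
\end{prop}

\begin{proof}
(a) The first assertion follows from the definitions. Let $(a,b,c,d)$ be harmonic in $P$, with $\rho(a),\rho(b),\rho(c)$ distinct. Since some $\{\infty,0,1,u_l\}$ is $\rho$-free, one of its elements $w$ has image off the chain through these three points. Then $\{a,b,c,w\}$ is $\rho$-free. So $(a,b,c,d,w)$ has a block, and $\rho$ is a conjugate of $A^*$ on it. Hence $\rho|_P$ is harmonic. Embed $\Omega$ in $\bC$ and apply Lemma \ref{lem:staudt}.

(b) The first two conditions of admissibility hold for every realization of $r$. On a block where $r$ projects to zero, a realization has no free set. On any other block it is a collineation of $A^*$, and near $r$ its class is negative on $D$. Apply Proposition \ref{prop:rigid}.

(c) Let $V^\circ\subset V$ be a dense open set on which the functions in $P\smallsetminus\{\infty\}$ are regular and take pairwise distinct values. The curves that miss $V^\circ$ have bounded degree. So do the curves meeting $V^\circ$ on which one of the finitely many nonconstant cross-ratios of $P$ becomes constant, since they are components of members of finitely many pencils. Let $G$ be any other irreducible curve.

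Evaluate $P$ at a generic point of $G$ in $V^\circ(\Omega)$. This gives an injective harmonic map whose free sets are exactly the sets with nonconstant cross-ratio on $V$. Extend it over each block by a copy of $A^*$. The result is admissible and lies over $G$.

Conversely, let $\rho$ be admissible with $G_\rho=G$. Since $P$ is built by harmonic conjugation, induction shows that $\rho|_P$ is evaluation at the generic point $(\rho(u_1),\ldots,\rho(u_s))$ of $G$. So its values lie in the function field of $G$, and every block contains a free set. Each block therefore carries a conjugate of $A^*$, which generates an extension of degree at most $[K:\bQ(u)]$, with $K$ as in the proof of Proposition \ref{prop:rigid}. Take for $e$ the product of these bounds over all blocks.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main-1}}

\textbf{Step 1. The surface.} Let $C$ be the genus two curve $y^2=1-2x^6$, with the involution $\sigma(x,y)=(-x,y)$. It has two double covers of elliptic curves:
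\[
\begin{aligned}
p&:C\to E=\{Y^2=1-2X^3\}, & (x,y)&\mapsto(x^2,y),\\
p'&:C\to E'=\{Y^2=X^3-2\}, & (x,y)&\mapsto(x^{-2},yx^{-3}).
\end{aligned}
\]
With the origins $O$ at infinity, $p\sigma=p$ and $p'\sigma=-p'$. The point $Q=(3,5)$ of $E'$ has infinite order by the Nagell--Lutz theorem, since $2Q$ is not integral. So $\alpha_0=p'^*\cO(Q-O)$ is a nontorsion line bundle of degree zero, and $\sigma^*\alpha_0=-\alpha_0$.

Put $V=C\times E$. For $b\ge0$, define
\[
\phi_b:V\to E,\qquad \phi_b(c,q)=p(c)+bq .
\]
For $b\ge1$, every fiber $G$ of $\phi_b$ is an \'etale cover of $C$ of degree $b^2$. It is also a double cover of the factor $E$, with involution $\sigma$, branched at $2b^2$ points. So $G$ is smooth and irreducible of genus $b^2+1$.

Let $\theta$ be the pullback of $\cO(2O)$ from the factor $E$, let $\alpha$ be the pullback of $\alpha_0$, and let $\Phi_b=\phi_b^*\cO(2O)$. Then $\theta\cdot G=4$ for every $b\geq 1$. The theorem of the cube gives
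\[
\Phi_b=\Phi_0+b\,(\Phi_1-\Phi_0-\theta)+b^2\theta .
\]
Each of $\Phi_0,\Phi_1,\theta,\alpha$ is pulled back from a curve, and a line bundle on a curve is a difference of two pullbacks of $\cO(1)$ from $\bP^1$. So we can choose an embedding $V\subset(\bP^1)^s$ over $\bQ$, with distinct nonconstant coordinates, such that all four extend to $(\bP^1)^s$. Then every $\Phi_b$ extends. We use the same letters for the pullbacks of these extensions under $U$.

The set $I$, the face $\cF$ and the integer $e$ are now fixed. Suppose, for a contradiction, that for some $m$ every ample line bundle on $\Mbar_I$ has a base point free multiple among its first $m$. Then $m!\,L$ is base point free for every ample $L$. Choose $b$ with
\begin{equation}\label{eq:b}
b^2\ge 8e\cdot m!,
\end{equation}
and large enough that Proposition \ref{prop:face}(c) applies to all fibers of $\phi_b$. Call an admissible $\rho$ \defn{vertical} if $G_\rho$ is such a fiber. Vertical configurations exist by that proposition.

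\textbf{Step 2. A smaller face.} By Lemma \ref{lem:approx} and Proposition \ref{prop:face}, an extremal class of $\cF$ either is killed by $U_*$ or is a limit of multiples of curves in $Y=U^{-1}(V)$. Hence $\Phi_b\ge0$ and $\alpha=0$ on $\cF$. In particular, $\cF_b=\cF\cap\Phi_b^\perp$ is a face.

Let $r\in\cF_b$ be extremal with $U_*r\ne0$. We claim that its ray is a limit of rays of vertical configurations. Apply Lemma \ref{lem:contracted} to $Y$ and to the sum of $\Phi_b$ and all the $X_S$ that vanish on $r$. It places $r$ in the closed convex cone spanned by curves on which $\Phi_b$ and these $X_S$ all have degree zero. The pieces of such a curve have the same property. For the $X_S$ this is because they are nef. For $\Phi_b$ it is because $U_*$ kills every piece except the one that separates $\infty,0,1$. By (C1), there are realizations $\rho$ of $r$ arbitrarily near its ray with $\Phi_b\cdot[\rho]=0$. By Proposition \ref{prop:face}, they are vertical.

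\textbf{Step 3. Two ample line bundles.} Let $t_0$ be the infimum of $(H\cdot[\rho])/(\theta\cdot[\rho])$ over all vertical $\rho$. Choose the integer $t$ with $t<t_0\le t+1$, and fix a vertical $\rho$ whose ratio is less than $t+2$.

The divisor $H-t\theta$ is positive on the extremal classes of $\cF_b$ killed by $U_*$, where it agrees with $H$. On any other extremal class $r$ of $\cF_b$, Step 2 shows that $U_*r$ is a positive multiple of the class of a fiber, so $\theta\cdot r>0$, and that $H\cdot r\ge t_0\,\theta\cdot r$. Thus $H-t\theta$ is positive on $\cF_b\smallsetminus\{0\}$, and so is $H-t\theta+\alpha$. Three applications of (C2) and Kleiman's criterion give integers $a_0,a_1,a_2$ such that
\[
L=H-t\theta+a_0\Phi_b+a_2\Xi_2+a_1\Xi_1\qquad\text{and}\qquad L+\alpha
\]
are both ample.

Write $f=f_\rho$ and $G=G_\rho$, and let $d\le e$ be the degree of $\Gamma_\rho\to G$. The divisors $\Phi_b,\Xi_1,\Xi_2$ vanish on $[\rho]$, so
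\begin{equation}\label{eq:small}
0<\deg f^*L=\deg f^*(L+\alpha)<2\deg f^*\theta=8d\le8e .
\end{equation}

\textbf{Step 4. Base points.} By assumption, $m!\,f^*L$ and $m!\,f^*(L+\alpha)$ are base point free. So are their norms under $\Gamma_\rho\to G$, because some section is nonzero on any given fiber of this map. The two norms differ by $d\,m!\,\alpha|_G$. By \eqref{eq:b} and \eqref{eq:small}, each is the pullback of $\cO(1)$ under a map $g:G\to\bP^1$ of degree less than $b^2$.

If $g$ did not factor through the double cover $G\to E$, then the Castelnuovo--Severi inequality \cite[Theorem 3.11.3]{Sti} would bound the genus of $G$ by
\[
b^2+1\le 2\cdot1+(2-1)(\deg g-1)=\deg g+1,
\]
which is false. Hence both norms are invariant under $\sigma$, and so is $d\,m!\,\alpha|_G$. Since $\sigma^*\alpha_0=-\alpha_0$, the bundle $\alpha|_G$ is torsion. Taking its norm under $G\to C$ shows that $\alpha_0$ is torsion, a contradiction. This proves the theorem for $n_0=|I|$ and $n=n_0$.

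\textbf{Step 5. More marked points.} Let $L$ be ample on $\Mbar_{0,n}$, and let $\pi:\Mbar_{0,n+1}\to\Mbar_{0,n}$ forget the last mark. Then $\pi^*L+\psi_{n+1}$ is ample, because $\pi$ and the Kapranov map embed $\Mbar_{0,n+1}$ in $\Mbar_{0,n}\times\bP^{n-2}$ \cite{KT,CGM}. Its restriction to a tautological section of $\pi$ is $L$. So its multiples have base points whenever those of $L$ do, and the theorem follows by induction on $n$. \qed

\begin{remark}
The proof shows that a failure of the F-conjecture for a single value of $n$ in characteristic zero already implies Theorem \ref{thm:main-1}. We do not know the least $n$ for which $\Mbar_{0,n}$ carries an ample line bundle that is not very ample.
\end{remark}

\end{document}
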